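# The dynamical André–Oort conjecture and relative Manin–Mumford for split rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when finitely many marked points in algebraic families of rational maps, over a base of any dimension, are simultaneously preperiodic on a Zariski dense set of parameters. Over $\overline{\mathbb Q}$, the same criterion governs parameters of small height. This proves the dynamical André–Oort conjecture of Baker and DeMarco in all dimensions, and the DeMarco–Mavraki conjecture for split endomorphisms of $(\mathbb P^1)^N$. It also gives the conjectured sharp bound $4d-1$ for the number of common preperiodic points of a general pair of maps of degree $d$.

## 1. Introduction

Bogomolov and Fu [BF] classified the quadruples of torsion points on elliptic curves whose images in $\mathbb P^1$ have constant cross-ratio. Such quadruples let two sets of projected torsion points meet more often than a count of parameters predicts; see [BFT]. Projected torsion points are the preperiodic points of Lattès maps, and the underlying question makes sense for all rational maps. *Can more than $m$ marked points in an $m$-parameter family be preperiodic on a dense set of parameters, without a dynamical relation forcing this?* We prove that they cannot.

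### 1.1. Definitions

Let $K$ be an algebraically closed field of characteristic zero. A *pair* $(f,a)$ consists of $f\in K(z)$ of degree at least 2 and $a\in\mathbb P^1(K)$.

The map $f$ is *exceptional* if it is conjugate to a power map, to plus or minus a Chebyshev polynomial, or to a Lattès map. An iterate of $f$ is then induced by an endomorphism of a group $G$, through a quotient $G\to G/\Gamma\subset\mathbb P^1$ by a finite group of automorphisms. Here $G$ is $\mathbb G_m$ or an elliptic curve. So there are three *types* of maps: non-exceptional, multiplicative and Lattès.

Two pairs $(f,a)$, $(g,b)$ with non-exceptional maps are *related* if $(a,b)$ lies on an irreducible curve in $\mathbb P^1\times\mathbb P^1$ that dominates both factors and is preperiodic under $(f^p,g^q)$ for some $p,q\ge1$. This forces $(\deg f)^p=(\deg g)^q$.

A finite collection $(f_i,a_i)_{i\in I}$ is *dependent* if one of the following holds, and *independent* otherwise.

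* **(R1)** Some $a_i$ is preperiodic for $f_i$.
* **(R2)** Two pairs with distinct indices are related.
* **(R3)** The points $a_i$ with $f_i$ exceptional lift to a point of a proper algebraic subgroup of the product of their groups $G_i$.

These notions are unchanged by extension of $K$. The *rank* is the largest size of an independent subcollection.

Let $S$ be an irreducible quasi-projective complex variety. A *pair over $S$* consists of morphisms $f:S\to\mathrm{Rat}_d$ and $a:S\to\mathbb P^1$. We apply the terms above with $K=\overline{\mathbb C(S)}$. For pairs $(f_i,a_i)$ of degrees $d_i$, let $\operatorname{var}(I)$ be the dimension of the image of $S$ in
$$\prod_{i\in I}(\mathrm{Rat}_{d_i}\times\mathbb P^1)/\mathrm{PGL}_2 .$$
Let $T_i$ be the bifurcation current of $(f_i,a_i)$ on the smooth locus of $S$ (see §2), and put $T_I=\bigwedge_{i\in I}T_i$.

A collection defined over $\overline{\mathbb Q}$ is *small* if, for every $\delta>0$, the set
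$$\Big\{t\in S(\overline{\mathbb Q}):\ \sum_i\hat h_{f_{i,t}}(a_i(t))<\delta\Big\}$$
is Zariski dense. Here $\hat h$ is the canonical height.

### 1.2. Results

**Theorem A.** *Let $(f_i,a_i)$, $1\le i\le N$, be pairs over $S$, of arbitrary degrees, and let $r$ be their rank. The following are equivalent.*

1. *The parameters at which all the $a_i$ are preperiodic are Zariski dense in $S$.*
2. *$|I|\le\operatorname{var}(I)$ for every independent $I$.*
3. *$T_I\ne0$ for every independent $I$.*
4. *$(T_1+\dots+T_N)^r\neq0$.*

*If the data are defined over $\overline{\mathbb Q}$, these are also equivalent to:*

5. *The collection is small.*

In particular, (1) or (5) implies $r\le\dim S$.

**Corollary B** (dynamical André–Oort, conjectured in [BD2]). *Let $f$ be a family of degree $d$ maps over $S$, with all $2d-2$ critical points marked. Suppose that the map from $S$ to the moduli space $\mathcal M_d$ is generically finite onto its image. Then postcritically finite maps are Zariski dense in $S$ if and only if the critical points have rank at most $\dim S$.*

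Now let $\Phi=(f_1,\dots,f_N)$ be a family over $S$ with all degrees equal, and let $\hat T_\Phi$ be its Green current. Let $\mathcal X\subset S\times(\mathbb P^1)^N$ be irreducible and flat over $S$. DeMarco and Mavraki [DM2] define $r_{\Phi,\mathcal X}$ as the least relative dimension of a $\Phi$-special subvariety containing $\mathcal X$. A subvariety is special, in particular, if its generic fibre is preperiodic under a polarized endomorphism commuting with an iterate of $\Phi$.

**Corollary C** ([DM2, Conjecture 1.1] for split maps). *The $\Phi$-preperiodic points are Zariski dense in $\mathcal X$ if and only if $\hat T_\Phi^{\,r_{\Phi,\mathcal X}}\wedge[\mathcal X]\ne0$.*

**Theorem D.** *Let $V\subset\mathrm{Rat}_d\times\mathrm{Rat}_e$ be irreducible, locally closed, and invariant under conjugating the two maps separately. Suppose that both generic maps are non-exceptional. Then, for all $(f,g)$ in a dense Zariski open subset of $V$,*
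$$\#\big(\mathrm{Prep}(f)\cap\mathrm{Prep}(g)\big)\le\dim V-3 .$$

For $V=\mathrm{Rat}_d\times\mathrm{Rat}_d$ the bound is $4d-1$. This is [DM1, Conjecture 1.3], and it is sharp by [DM1, Corollary 1.6]. For fixed non-exceptional $f$ and $g$, the theorem says that a Zariski general Möbius map sends at most three preperiodic points of $f$ to preperiodic points of $g$.

The main new ingredient is a rigidity theorem for bifurcation measures.

**Theorem E.** *Let $(f_i,a_i)$, $0\le i\le m$, be pairs over a variety of dimension $m\geq1$. Suppose that, for some $c>0$,*
$$T_0\wedge T_2\wedge\dots\wedge T_m=c\,T_1\wedge T_2\wedge\dots\wedge T_m\neq0. \tag{1.1}$$
*Then $f_0$ and $f_1$ have the same type. If they are non-exceptional, then $(f_0,a_0)$ and $(f_1,a_1)$ are related.*

### 1.3. Previous results

Over a curve, the problem was solved for elliptic schemes in work beginning with Masser and Zannier [MZ], and for polynomials by Favre and Gauthier [FG], after Baker and DeMarco [BD1, BD2]. Ji and Xie [JX] proved Corollary B for curves.

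Over bases of any dimension, three main cases were known.

* Constant maps were treated by Ghioca, Nguyen and Ye [GNY].
* Lattès maps were treated by Kühne [Kü]. See Gao and Habegger [GH] for general abelian schemes.
* DeMarco and Mavraki [DM3] treated the $(1+\dim S)$-th fibre powers of families of positive-dimensional subvarieties, after Mavraki–Schmidt [MS] and Gong–Yap [GY].

The uniform bound conjectured in [BFT] is a theorem [Po, Kü]. Its extension to all rational maps was proved in [DM3] and by Ji and Yap [JY], with an unspecified constant.

To my knowledge, Corollary B was open in dimension at least two, and Theorem A was open even for two arbitrary marked points over a curve. We do not use [DM3], [GY] or [JY].

### 1.4. Method

Arithmetic equidistribution produces identities of the form (1.1). We show that (1.1) restricts to every local hypersurface along which $a_m$ follows a point of a repelling Cantor set (§3). There are uncountably many such hypersurfaces, so the problem reduces to a local one in one parameter.

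We solve the local problem by rescaling at parameters where $a_1$ lands in a repelling Cantor set (§4). No expansion along the orbit of $a_0$ is assumed: we deduce it from the equality of measures. A Hodge index argument (§5) handles the degenerate cases, where equidistribution does not apply directly.

Rescaling goes back to Tan Lei [Ta] and Buff–Epstein [BE]. It is combined with rigidity of Julia sets in [JX]. The use of Cantor sets to approximate bifurcation currents is due to Dujardin [Du].

## 2. Tools

We freely replace $S$ by a smooth Zariski open subset or by a generically finite cover.

Let $\omega$ be the Fubini–Study form of mass one on $\mathbb P^1$. A holomorphic family $f$ of degree $d$ over a complex manifold $\Lambda$ has a Green current $\hat T_f=\omega+dd^cu_f$ on $\Lambda\times\mathbb P^1$, with $u_f$ continuous. Its slices are the maximal entropy measures $\mu_{f_t}$. For a marked point $a$, put
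$$a^{[n]}(t)=f_t^n(a(t)),\qquad T_a=(\mathrm{id},a)^*\hat T_f .$$
Then $T_{a^{[n]}}=d^nT_a$ and $T_a\wedge T_a=0$. Replacing $f$ by an iterate does not change $T_a$.

By a *product* we mean a wedge product, possibly empty, of closed positive $(1,1)$-currents with continuous local potentials. Products are pulled back and restricted factor by factor. For a singular subvariety we restrict to the regular locus. By Bedford–Taylor theory, products are continuous under locally uniform convergence of potentials, and they put no mass on nowhere dense analytic sets.

We use five known results.

**Theorem 2.1** (DeMarco [De, Theorem 1.4]; see [DM1, §2.6]). *If $(f,a)$ is a pair over a smooth irreducible quasi-projective variety and $T_a=0$, then $a$ is preperiodic or all the pairs $(f_t,a(t))$ are conjugate.*

**Theorem 2.2** (Levin [Le]; in this form [DFG, Corollary 2.4]). *Let $f\in\mathbb C(z)$ be non-exceptional, let $U$ be a connected open set meeting its Julia set, and let $C\geq1$. Only finitely many holomorphic maps $\sigma:U\to\mathbb P^1$ satisfy $\sigma^*\mu_f=c\mu_f$ for some $c\in[C^{-1},C]$.*

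**Theorem 2.3** (Dujardin–Favre–Gauthier [DFG, Theorem A]). *Let $f,g\in\mathbb C(z)$ be non-exceptional, and let $\sigma$ be a nonconstant holomorphic map on a disc with $\sigma^*\mu_g=c\mu_f$, $c>0$. Suppose that $\sigma$ sends a repelling periodic point of $f$ to a preperiodic point of $g$. Then the graph of $\sigma$ lies in an irreducible algebraic curve that is preperiodic under some $(f^p,g^q)$.*

**Theorem 2.4** (Yuan–Zhang [YZ]). *For a small collection over an $m$-dimensional base, the nonzero measures $T_I$ with $|I|=m$ are all proportional.*

Here is the deduction from [YZ]. By Theorem 6.1.1 there, each pair defines a nef adelic line bundle $\overline L_i$ on $S$, with height $\hat h_{f_{i,t}}(a_i(t))$ and curvature $T_i$. Choose one generic sequence along which all these heights tend to zero. If $T_I\neq0$, then $\sum_{i\in I}\overline L_i$ has positive degree by Lemma 5.4.4, and $S$ has height zero for it by Theorem 5.3.3. By Theorem 5.4.3, the Galois orbits of the sequence equidistribute to $T_I/\int T_I$. The sequence does not depend on $I$.

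**Theorem 2.5** (Zhang [Zh]; Kühne [Kü]). *Let $S/\overline{\mathbb Q}$ have dimension $m$. Let $P$ be a section of $\mathbb G_m^{m+1}\times S$, or of a fibre product of $m+1$ elliptic schemes over $S$. Suppose that for each $\delta>0$ the parameters where $P$ has canonical height less than $\delta$ are Zariski dense. Then $P$ lies in a proper algebraic subgroup of the geometric generic fibre.*

So a small collection of $m+1$ pairs over an $m$-dimensional base is dependent if its maps are all multiplicative or all Lattès.

## 3. Leaves

Let $(f,a)$ be a holomorphic pair over a connected complex manifold $\Lambda$, and let $t_0\in\Lambda$. Write $\mathbb D$ for the unit disc. After replacing $f$ by an iterate and changing the coordinate on $\mathbb P^1$, we can find a ball $\Omega\ni t_0$, a constant $\kappa>0$ and holomorphic maps $h_0,h_1:\Omega\times\mathbb D\to\mathbb D$, with images in disjoint compact subsets of $\mathbb D$, such that
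$$f_t(h_j(t,z))=z,\qquad \kappa|z-z'|\le|h_j(t,z)-h_j(t,z')|\le\tfrac12|z-z'| .$$
This is the usual *horseshoe*. To construct it, take a repelling periodic point of $f_{t_0}$ outside the critical orbits, and use inverse branches along its cycle and along a homoclinic orbit.

Let $\Sigma=\{0,1\}^{\mathbb N}$, with shift $\varsigma$ and uniform Bernoulli measure $\nu$. For $\varepsilon\in\Sigma$ put
$$h_{\varepsilon,n}(t,\cdot)=h_{\varepsilon_1}(t,\cdot)\circ\dots\circ h_{\varepsilon_n}(t,\cdot).$$
These maps converge uniformly to a holomorphic function $x_\varepsilon(t)$, with values in the Julia set of $f_t$. We have $f_t(x_\varepsilon(t))=x_{\varsigma\varepsilon}(t)$. If $\varepsilon$ and $\varepsilon'$ first differ at place $n$, then
$$C^{-1}\kappa^n\le|x_\varepsilon-x_{\varepsilon'}|\le C2^{-n}. \tag{3.1}$$

A *leaf* of $(f,a)$ is a connected open piece $D$ of a hypersurface $\{a^{[n]}=x_\varepsilon\}$, for some horseshoe, such that the differential of $a^{[n]}-x_\varepsilon$ vanishes nowhere on $D$.

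**Lemma 3.1.** *If $R$ is a product and $T_a\wedge R\ne0$, there are uncountably many pairwise disjoint leaves $D$ with $R|_D\ne0$.*

*Proof.* Take a horseshoe near a point of the support of $T_a\wedge R$. Using the chordal distance, put
$$u(t,z)=\int\log\operatorname{dist}(z,x_\varepsilon(t))\,d\nu(\varepsilon).$$
By (3.1), there is $\alpha>0$ with $\nu\{\varepsilon:\operatorname{dist}(z,x_\varepsilon(t))<\rho\}=O(\rho^\alpha)$ uniformly. So $u$ is continuous.

Let $D_{\varepsilon,n}$ be the divisor of zeros of $a^{[n]}-x_\varepsilon$ in $\Omega$. For each $n$ it is defined for all but at most one $\varepsilon$. By the Poincaré–Lelong formula,
$$d^{-n}\int[D_{\varepsilon,n}]\,d\nu(\varepsilon)=T_a+d^{-n}dd^c\big((u-u_f)(t,a^{[n]}(t))\big).$$
The potential of the last term tends to zero locally uniformly. Hence, for some $n$, we have $R\wedge[D_{\varepsilon,n}]\neq0$ for a set of $\varepsilon$ of positive measure. These divisors are pairwise disjoint, and $R\wedge[D_{\varepsilon,n}]$ puts no mass on the singular locus of the support of $D_{\varepsilon,n}$. It remains to show that only countably many of them are non-reduced. The argument follows [BLS].

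A multiple component gives an isolated multiple zero on some line defined over $\mathbb Q(i)$. So we may assume that $\Omega$ is a disc. We show that the set of $(t,\varepsilon)$ such that $t$ is an isolated multiple zero of $a^{[n]}-x_\varepsilon$ is discrete, and hence countable.

Suppose that other points $(t_j,\varepsilon^j)$ of this set converge to one of its points $(0,\varepsilon)$. Put $\varphi=a^{[n]}-x_\varepsilon$ and $\delta_j=x_{\varepsilon^j}-x_\varepsilon$. For large $j$ we have $\varepsilon^j\ne\varepsilon$, so $0<|\delta_j|<2$. The Schwarz–Pick lemma gives $|\delta_j'/\delta_j|\le C\log(2/|\delta_j|)$ near $0$. At $t_j$ we have $\varphi=\delta_j$ and $\varphi'=\delta_j'$. Thus $t_j\neq0$ and $|t_j|^{-1}=O(\log|t_j|^{-1})$, which is absurd. ∎

**Rescaling at a leaf.** Let $D$ be a leaf. Replacing $a$ by an iterate, assume that its equation is $a=x_\varepsilon$. Near a point of $D$ choose coordinates $t=(y,w)$, with $w=a-x_\varepsilon$ and with $y$ in a ball $B$. The equation
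$$a(t)=h_{\varepsilon,n}(t,z) \tag{3.2}$$
reads $w=h_{\varepsilon,n}(t,z)-x_\varepsilon(t)$, and the right side tends to zero uniformly. By Rouché's theorem, for large $n$ and all $(y,z)\in B\times\mathbb D$ it has a unique solution $w_n(y,z)$ in a fixed small disc. The holomorphic maps $\phi_n(y,z)=(y,w_n(y,z))$ satisfy
$$a^{[n]}(\phi_n(y,z))=z,\qquad \phi_n(y,z)\to(y,0)\ \text{ uniformly}. \tag{3.3}$$
In particular, they are open embeddings.

**Lemma 3.2.** *Let $R,R'$ be products of $\dim\Lambda-1$ factors. If $T_a\wedge R=T_a\wedge R'$, then $R|_D=R'|_D$ for every leaf $D$.*

*Proof.* By (3.3), $d^n\phi_n^*T_a=(\phi_n,z)^*\hat T_f$. Let $\pi:B\times\mathbb D\to B$ be the projection. Convergence of potentials gives
$$d^n\phi_n^*(T_a\wedge R)\ \longrightarrow\ \hat T_f\wedge \pi^*(R|_D)=\int_B\delta_y\otimes\mu_{f_y}|_{\mathbb D}\ d(R|_D)(y).$$
Since $\mu_{f_y}(\mathbb D)>0$ for every $y$, the limit determines $R|_D$ on $B$. ∎

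**Lemma 3.3.** *Let $(f,a)$ be a pair over a smooth variety $S$, and let $R$ be a product with $T_a\wedge R\ne0$. The prime divisors $D$ on which $a$ is preperiodic and $R|_D\ne0$ have Zariski dense union.*

*Proof.* The hypothesis holds on every dense Zariski open subset, so it suffices to find one such divisor. Take a leaf $\{a^{[n]}=x_\varepsilon\}$ from Lemma 3.1, and approximate $\varepsilon$ by periodic sequences. The resulting hypersurfaces converge locally, as graphs, to the leaf. So $R$ is nonzero on one of them. If the period is $l$, this hypersurface lies in the algebraic set $\{a^{[n+l]}=a^{[n]}\}$, which is proper because $T_a\ne0$. ∎

Applying this repeatedly gives the following statement.

> $(\ast)$ If $T_I\wedge R\ne0$, the irreducible subvarieties of codimension $|I|$ on which all $a_i$, $i\in I$, are preperiodic and $R\neq0$ have Zariski dense union.

**Lemma 3.4.** *(a) Suppose that $B$ is independent and $B\cup\{j\}$ is dependent. Then for $t$ in a dense Zariski open set, if all $a_i(t)$, $i\in B$, are preperiodic, so is $a_j(t)$.*

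*(b) If $I$ is dependent, then $T_I=0$.*

*Proof.* (a) Case (R1) is clear. In case (R2), the finitely many curves in the orbit of the relation have finite projections, and this persists over an open set of parameters. In case (R3), the subgroup surjects onto the product of the groups indexed by $B$, because $B$ is independent. Being proper, it has finite kernel. This too persists over an open set.

(b) We may assume that $I=B\cup\{j\}$ is minimal dependent, and that (a) holds on all of $S$. If $T_I\ne0$, then $(\ast)$ gives a subvariety $Y$ on which the $a_i$, $i\in B$, are preperiodic and $T_j\ne0$. By (a), $a_j(t)$ is preperiodic for every $t\in Y$. One of the countably many preperiodicity equations then holds on all of $Y$. So $T_j|_Y=0$, a contradiction. ∎

## 4. Proof of Theorem E

Given two holomorphic pairs $(f,a)$ and $(g,b)$, call a parameter $t$ *good* if $f_t$ and $g_t$ have the same type and, when they are non-exceptional, $(f_t,a(t))$ and $(g_t,b(t))$ are related.

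**Proposition 4.1.** *Let $(f,a)$ and $(g,b)$ be holomorphic pairs over a Riemann surface, with $T_b=cT_a\ne0$. Then uncountably many parameters are good.*

*Proof.* **Step 1: choice of parameters.** By Lemma 3.1, after replacing $f$ by an iterate, some function $a^{[N]}-x_{\varepsilon^0}$ has a simple zero. By Hurwitz's theorem, so does $a^{[N]}-x_\varepsilon$ for every $\varepsilon$ near $\varepsilon^0$. Distinct sequences give distinct zeros. Uncountably many of these $\varepsilon$ have no periodic sequence in their $\omega$-limit set under the shift: take those with a Sturmian tail. We show that each such zero is good. Fix one, and call it $t=0$.

Replacing marked points by iterates is harmless. Indeed, $(f_0^i,g_0^j)$ is finite and commutes with $(f_0^p,g_0^q)$, so the components of the preimage of a preperiodic curve are preperiodic. Changing $c$, we may therefore assume $N=0$. Let $d=\deg f$ and $e=\deg g$. The rescaling maps $\phi_n$ of (3.3) are now defined on $\mathbb D$, and they tend uniformly to $0$.

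**Step 2: normality.** Choose integers $l(n)$ with $1\le e^{l(n)}/d^n<e$. Put
$$\sigma_n=b^{[l(n)]}\circ\phi_n:\mathbb D\to\mathbb P^1,\qquad c_n=c\,e^{l(n)}/d^n .$$
The hypothesis gives
$$(\phi_n,\sigma_n)^*\hat T_g=c_n\,(\phi_n,\mathrm{id})^*\hat T_f . \tag{4.1}$$

We claim that $(\sigma_n)$ is normal; compare [DFG, Lemma 2.3]. If not, Zalcman's lemma gives $n_j\to\infty$, $z_j\to z_*\in\mathbb D$ and $\rho_j\to0$ such that $\sigma_{n_j}(z_j+\rho_j\zeta)$ converges to a nonconstant map $\chi:\mathbb C\to\mathbb P^1$. Pull (4.1) back by $\zeta\mapsto z_j+\rho_j\zeta$. The left side tends to $\chi^*\mu_{g_0}$, which is nonzero by Picard's theorem. The right side tends to zero, because $c_n$ is bounded and the potentials of the pulled-back $\hat T_f$ tend to a constant. This proves the claim.

By (4.1), every limit of $(\sigma_n)$ belongs to
$$\mathcal F=\{\tau:\mathbb D\to\mathbb P^1\text{ holomorphic}:\ \tau^*\mu_{g_0}=c'\mu_{f_0}\text{ for some }c'\in[c,ce]\}.$$
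Since $\mu_{f_0}(\mathbb D)>0$, the elements of $\mathcal F$ are nonconstant. Fix $\tau_*\in\mathcal F$ and a disc, meeting the Julia set of $f_0$, on which $\tau_*$ is injective.

Near a general point of its Julia set, an exceptional map has a continuous family of measure-preserving local symmetries. They come from translations in the maximal compact subgroup of $G(\mathbb C)$. Transporting them by $\tau_*$ and applying Theorem 2.2 shows that $f_0$ is exceptional if and only if $g_0$ is. An exceptional map is Lattès exactly when its Julia set has interior. So $f_0$ and $g_0$ have the same type. From now on, assume that they are non-exceptional.

**Step 3: the limits are algebraic.** Theorem 2.2, applied to the maps $\tau\circ\tau_*^{-1}$, shows that $\mathcal F$ is finite. Hence $(c_n)$ has finitely many limit points, and so $\log d/\log e$ is rational. Choose $p,q\geq1$ with $d^p=e^q$. Then $l(n+p)=l(n)+q$. From now on, $n$ runs through the multiples of $p$.

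Choose $\tau_n\in\mathcal F$ with $\operatorname{dist}(\sigma_n,\tau_n)\to0$ locally uniformly. Let $H_n=h_{\varsigma^n\varepsilon,p}$ and $k_n=H_n(0,\cdot)$. If $t=\phi_{n+p}(z)$, uniqueness in (3.2) gives $t=\phi_n(H_n(t,z))$. Therefore
$$\sigma_{n+p}(z)=g_t^q\big(\sigma_n(H_n(t,z))\big).$$
There are only finitely many triples $(\tau_n,\tau_{n+p},H_n)$. Pass to the limit along each triple that occurs infinitely often. For all large $n$ this gives
$$\tau_{n+p}=g_0^q\circ\tau_n\circ k_n\quad\text{on }\mathbb D. \tag{4.2}$$

For each large $n$ there is $j\geq1$ with $\tau_{n+pj}=\tau_n$. Then $\tau_n=g_0^{qj}\circ\tau_n\circ k$, where $k$ is a contracting inverse branch of $f_0^{pj}$. The fixed point of $k$ is a repelling periodic point of $f_0$, and $\tau_n$ sends it to a periodic point of $g_0$. By Theorem 2.3, the graph of $\tau_n$ lies in a preperiodic curve. This curve dominates both factors, since $\tau_n$ is nonconstant.

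**Step 4: the marked points lie on the curve.** Put $x_n=a^{[n]}(0)$ and $y_n=b^{[l(n)]}(0)$. The points $x_n$ lie in the Cantor set $Q=\{x_\eta(0):\eta\in\Sigma\}$, on which $f_0$ is conjugate to the shift. We have $k_n(x_{n+p})=x_n$ and $\phi_n(x_n)=0$. So $y_n=\sigma_n(x_n)$, and
$$\operatorname{dist}(y_n,\tau_n(x_n))\to0. \tag{4.3}$$
It remains to prove that $y_n=\tau_n(x_n)$ for large $n$.

First, the spherical derivative of $\tau_n$ at $x_n$ is bounded below for large $n$. Otherwise, along a subsequence, $\tau_n=\tau$ and $x_n$ tends to a critical point $x\in Q$ of $\tau$. Fix $j$, iterate (4.2) $j$ times, and pass to a further subsequence on which all the maps involved are fixed. The chain rule shows that $f_0^{pj}(x)$ is a critical point of an element of $\mathcal F$. There are finitely many such points in $Q$, so $x$ is preperiodic. The $\omega$-limit set of $\varepsilon$ then contains a periodic sequence, contrary to Step 1.

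So there is $\rho>0$ such that, for large $n$, $\tau_n$ is injective on $U_n=D(x_n,\rho)\subset\mathbb D$, and $\tau_n(U_n)$ contains a ball of fixed radius about $\tau_n(x_n)$. By (4.3), $y_n=\tau_n(w_n)$ for a unique $w_n\in U_n$, and $|w_n-x_n|\to0$.

The set $k_n(U_{n+p})$ contains a disc of fixed radius about $x_n$. So for large $n$ we can write $w_n=k_n(w')$ with $w'\in U_{n+p}$. By (4.2),
$$\tau_{n+p}(w')=g_0^q(y_n)=y_{n+p},$$
so $w'=w_{n+p}$. Hence $|w_n-x_n|\le\frac12|w_{n+p}-x_{n+p}|$ for all large $n$. Since these distances tend to zero, they vanish for all large $n$. ∎

*Proof of Theorem E.* We first consider holomorphic pairs over a connected $m$-dimensional manifold. We claim that (1.1) implies that the good parameters for $(f_0,a_0)$ and $(f_1,a_1)$ are not contained in any countable union of proper analytic subsets $E_j$.

For $m=1$ this is Proposition 4.1. For $m>1$, Lemma 3.1 gives uncountably many disjoint leaves of $(f_m,a_m)$ on which $T_1\wedge\dots\wedge T_{m-1}\ne0$. Each $E_j$ contains only countably many of them, so some such leaf $D$ lies in no $E_j$. By Lemma 3.2, (1.1) holds on $D$ with $T_m$ removed. Induction, applied to $D$ and the sets $E_j\cap D$, proves the claim.

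Algebraic data are defined over a countable algebraically closed field $k\subset\mathbb C$. By the claim, some good parameter $t$ lies on no proper $k$-subvariety of $S$. Evaluation at $t$ embeds $k(S)$ in $\mathbb C$. The conclusion at $t$ is therefore the conclusion for the geometric generic fibre. ∎

## 5. Vanishing products restrict to divisors

Lemma 3.2 applies only where the relevant orbit is repelling. We also need a statement on the whole of an algebraic divisor.

**Proposition 5.1.** *Let $(f_i,a_i)$, $0\le i\le k$, be pairs over a smooth variety $S$ of dimension $m>k\ge1$. Suppose that*
$$T_0\wedge T_1\wedge\dots\wedge T_k=0,\qquad T_1\wedge\dots\wedge T_k\ne0 .$$
*Put $T'=T_2\wedge\dots\wedge T_k$.*

*(a) If $\varphi$ is a regular function and $T_1\wedge T'\wedge\varphi^*\omega=0$, then $T_0\wedge T'\wedge\varphi^*\omega=0$.*

*(b) If $a_1$ is preperiodic on a prime divisor $D$, then $(T_0\wedge T')|_D=0$.*

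*Proof.* Shrink $S$, keeping the generic point of $D$ in case (b). We may assume that $S$ is closed in an affine space with coordinates $x$. We may also assume that $f_i$ and $a_i$ have regular homogeneous lifts $F_i$ and $A_i$, with $\operatorname{Res}(F_i)$ and $A_i$ nowhere zero. In case (b), we arrange that $D=\{s=0\}$ and that some regular vector field $\partial$ satisfies $\partial s=1$.

**Step 1: continuity of masses.** We use the cutoff argument of Gauthier and Vigny [GV]. Put
$$\psi=1+\tfrac12\log(1+\|x\|^2),\qquad\omega_S=dd^c\psi,\qquad\|v\|_\psi=\sup|v|/\psi .$$
Let $\mathcal L$ be the cone of continuous plurisubharmonic functions of finite norm. The functions
$$\chi_\rho=\rho^{-1}\big(\max(\psi,2\rho)-\max(\psi,\rho)\big)$$
have compact support and increase to 1.

Let $\Theta$ be a product of $m-1$ factors. By Stokes' theorem, $dd^c\max(\psi,\rho)\wedge\Theta$ has the same mass as $\omega_S\wedge\Theta$. Hence, for $v\in\mathcal L-\mathcal L$,
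$$\Big|\int\chi_\rho\,dd^cv\wedge\Theta\Big|=\Big|\int v\,dd^c\chi_\rho\wedge\Theta\Big|\le4\|v\|_\psi\int\omega_S\wedge\Theta .$$
By induction on the number of factors different from $\omega_S$, all products of $m$ factors with potentials in $\mathcal L$ have finite mass. Moreover,
$$\Big|\int_S dd^cv_1\wedge\dots\wedge dd^cv_m\Big|\le C\prod_j\|v_j\|_\psi \tag{5.1}$$
for $v_1\in\mathcal L-\mathcal L$ and $v_2,\dots,v_m\in\mathcal L$.

Call a form *algebraic* if it equals $\lambda\,dd^c\log\|P\|$, where $\lambda>0$ and $P$ is a tuple of regular functions without common zero. Its potential lies in $\mathcal L$ by the Nullstellensatz. The forms
$$T_{i,n}=d_i^{-n}(a_i^{[n]})^*\omega=dd^cv_{i,n},\qquad v_{i,n}=d_i^{-n}\log\|F_i^n(A_i)\|,$$
are algebraic. The resultant estimate $\big|\log\|F_{i,t}(Z)\|-d_i\log\|Z\|\big|\le C\psi(t)$ shows that $T_i=dd^cv_i$ with
$$\|v_i-v_{i,n}\|_\psi=O(2^{-n}). \tag{5.2}$$

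**Step 2: the Hodge index theorem.** Put $R=T'\wedge\omega_S^{m-k-1}$ and $q(\alpha,\beta)=\int\alpha\wedge\beta\wedge R$. Masses of products of algebraic forms are intersection numbers of nef classes on a smooth compactification. Let $\beta$ be algebraic. By the Hodge index theorem, (5.1) and (5.2), the Gram matrix of $q$ on $T_0,T_1,\omega_S,\beta$ has at most one positive eigenvalue. Modulo its kernel, totally isotropic subspaces therefore have dimension at most one.

The span of $T_0$ and $T_1$ is totally isotropic, and $q(T_1,\omega_S)>0$. With $c=q(T_0,\omega_S)/q(T_1,\omega_S)$, we obtain
$$q(T_0,\beta)=c\,q(T_1,\beta)\quad\text{for every algebraic }\beta. \tag{5.3}$$
Taking $\beta=\varphi^*\omega$ proves (a).

**Step 3: approximating $D$.** Consider the algebraic forms
$$\beta_M=\tfrac12dd^c\log\big(1+|s|^2(1+\|x\|^2)^M\big).$$
Their potentials have norm $O(M)$. Let $\Theta$ be $T_0\wedge R$ or $T_1\wedge R$, and let $\Theta_n$ be obtained from it by replacing each $T_i$ by $T_{i,n}$. We claim that for a large integer $C_0$ and $M=C_0(n+1)$,
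$$\int_D\Theta_n=\int_S(\beta_M-M\omega_S)\wedge\Theta_n . \tag{5.4}$$

Assume this for the moment. By Step 1 on $D$, the left side tends to $\int_D\Theta$. Replacing $\Theta_n$ by $\Theta$ on the right causes an error $O(n2^{-n})$. So (5.3) gives
$$\int_DT_0\wedge R=c\int_DT_1\wedge R=0,$$
which proves (b).

**Step 4: proof of (5.4).** By Crofton's formula, $\Theta_n$ is a constant multiple of an average of fibres $\Gamma=\xi^{-1}(y)$. Here $\xi:S\to(\mathbb P^1)^{m-1}$ has as coordinates the relevant $a_i^{[n]}$ and $m-k-1$ linear forms, and the average is over $y$ and these forms.

Fix $\xi$ and take $y$ general. Then $\Gamma$ is a smooth curve transverse to $D$, or is empty. Since $\dim D=m-1$, the map $\xi|_D$ is proper over a Zariski neighbourhood of $y$. It suffices to prove
$$\#(\Gamma\cap D)=\int_\Gamma(\beta_M-M\omega_S).$$

For each place $P$ of $\Gamma$ at infinity, let $e_P>0$ be the largest pole order of a coordinate $x_j$. Then
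$$\int_\Gamma\omega_S=\sum_Pe_P,\qquad\int_\Gamma\beta_M=\sum_P\max(0,Me_P-\operatorname{ord}_Ps),\qquad\#(\Gamma\cap D)=-\sum_P\operatorname{ord}_Ps .$$
So we need only show that $\operatorname{ord}_Ps\le Me_P$ for every $P$.

Suppose not. Regard $P$ as a point of $S(\mathbb C((\varpi)))$, with $\varrho:=\|x(P)\|>1$ and $|s(P)|<\varrho^{-M}$ in the non-archimedean norm. Below, $C$ denotes constants independent of $n$, $M$ and $P$. For $\theta\in\mathbb C[S]$ set
$$\theta(P')=\sum_{j\ge0}\frac{(-s(P))^j}{j!}\,(\partial^j\theta)(P).$$
Since $\deg\partial^j\theta\le\deg\theta+Cj$, the series converges when $M>C$. By the Leibniz rule it defines a point $P'\in S(\mathbb C((\varpi)))$. We have $s(P')=0$ and $\|x(P')-x(P)\|\le\varrho^{C-M}$. In particular, $\|x(P')\|=\varrho$.

The coefficients of $F_i$ and the inverse of its resultant have size at most $\varrho^C$ at $P$ and $P'$. In the chordal metric this gives
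$$\operatorname{dist}\big(f_{i,P}(z),f_{i,P'}(z')\big)\le\varrho^{C}\max\big(\operatorname{dist}(z,z'),\varrho^{-M}\big).$$
Similarly, $\operatorname{dist}(a_i(P),a_i(P'))\le\varrho^{C-M}$. By induction,
$$\operatorname{dist}\big(a_i^{[n]}(P),a_i^{[n]}(P')\big)\le\varrho^{C(n+1)-M}<1$$
when $C_0>C$. The same bound holds for the linear coordinates of $\xi$. So $\xi(P')$ reduces to $y$ modulo $\varpi$. By properness, $P'$ extends to a $\mathbb C[[\varpi]]$-point of $D$. This contradicts $\|x(P')\|>1$. ∎

## 6. Proof of Theorem A

We use two constructions.

**Normalization.** Let $I$ be independent. No $a_i$ is preperiodic, so after shrinking $S$ we can conjugate each pair so that $(a_i,a_i^{[1]},a_i^{[2]})=(0,1,\infty)$. Two pairs in this form are conjugate only if they are equal. The collection is then pulled back from the image of $S$ in $\prod_{i\in I}\mathrm{Rat}_{d_i}$, which has dimension $\operatorname{var}(I)$. Passing to a smooth open part of this image preserves independence, smallness, and the vanishing or nonvanishing of each $T_J$. In particular,
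$$T_I\ne0\ \Longrightarrow\ |I|\le\operatorname{var}(I). \tag{6.1}$$

**Auxiliary pairs.** Choose an elliptic curve $E/\overline{\mathbb Q}$ isogenous to none of the groups $G_i$. Let $g$ be the Lattès map induced by doubling on $E/\{\pm1\}$. The pullback of $\mu_g$ to $E$ is a Haar measure, so $\mu_g\ge c\,\omega$ for some $c>0$.

If $(b_1,\dots,b_l):S\to\mathbb A^l$ is dominant, adjoining the pairs $(g,b_j)$ preserves independence. Indeed, every connected algebraic subgroup of $(\prod G_i)\times E^l$ is a product of subgroups of the two factors, and the algebraic subgroups of $E^l$ are constant.

**Proposition 6.1.** *Let $I=\{0,\dots,k\}$ be an independent collection defined over $\overline{\mathbb Q}$. Suppose that $T_I=0$ and that $T_J\ne0$ for every proper subset $J$. Then $\operatorname{var}(I)=k$, and the collection is not small.*

*Proof.* Normalize, with $S$ smooth and affine. Then $m=\dim S=\operatorname{var}(I)\ge k$. Suppose that $m>k$ or that the collection is small. We derive a contradiction.

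If $k=0$, Theorem 2.1 gives $m=0$. Smallness then says that $a_0$ has canonical height zero. So $a_0$ is preperiodic, contrary to independence.

Next suppose that all $f_i$ are multiplicative. After a finite cover and conjugation they are constant. The map $a=(a_i):S\to(\mathbb P^1)^{k+1}$ is generically finite onto its image. It is not dominant, since $T_I=a^*(\mu_{f_0}\otimes\dots\otimes\mu_{f_k})=0$. So $m=k$, the collection is small, and Theorem 2.5 contradicts independence.

We may now assume that $k\ge1$ and that not all maps are multiplicative.

*Claim.* After adjoining $m-k$ auxiliary pairs $(g,a_{k+1}),\dots,(g,a_m)$, the collection is independent and small, and
$$\bigwedge_{0\le j\le m,\ j\ne i}T_j\ne0\qquad\text{for }0\le i\le k. \tag{6.2}$$

If $m=k$ there is nothing to prove, so let $m>k$. Each $\mathrm{Rat}_{d_i}$ is affine. The sum of the forms $\varphi^*\omega$, over affine coordinates $\varphi$ of these varieties, is a Kähler form on $S$. So some coordinate $\varphi$ satisfies $T_{I\setminus\{0\}}\wedge\varphi^*\omega\neq0$. The hypotheses of Proposition 5.1 hold for every ordering of $I$, so part (a) gives
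$$T_{I\setminus\{i\}}\wedge\varphi^*\omega\ne0\quad\text{for every }i\in I .$$
Renumber so that $\varphi$ is a function of $f_0$. Put $a_{k+1}=\varphi$.

Choose linear forms $a_{k+2},\dots,a_m$ over $\overline{\mathbb Q}$ such that
$$T_{I\setminus\{i\}}\wedge\bigwedge_{j>k}a_j^*\omega\neq0\quad\text{for every }i\in I.$$
This is possible because, for each $i$, the tuples that fail lie in a real algebraic set. That set is proper, since a nonzero positive current has nonzero trace. As $\mu_g\ge c\,\omega$, we obtain (6.2). In particular, $(a_{k+1},\dots,a_m)$ is dominant, so the enlarged collection is independent.

To prove smallness, we build chains $S=Y_0\supset Y_1\supset\dots\supset Y_k$. Each $Y_j$ is the smooth locus of a prime divisor of $Y_{j-1}$ on which $a_j$ is preperiodic, and
$$(T_{j+1}\wedge\dots\wedge T_m)|_{Y_j}\ne0,\qquad(T_0\wedge T_{j+1}\wedge\dots\wedge T_k)|_{Y_j}=0 .$$
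Given $Y_{j-1}$, Lemma 3.3 supplies a Zariski dense family of divisors satisfying the first condition. Proposition 5.1(b) shows that they satisfy the second.

On $Y_k$ we have $T_0=0$ and $T_{k+1}\ne0$. So $\varphi$ is nonconstant on $Y_k$, and by our normalization the pairs $(f_{0,t},a_0(t))$, $t\in Y_k$, are not all conjugate. By Theorem 2.1, $a_0$ is preperiodic on $Y_k$. By $(\ast)$, the points where $a_{k+1},\dots,a_m$ are also preperiodic are dense in $Y_k$. The varieties $Y_k$ have dense union in $S$.

Thus the simultaneous preperiodicity locus is dense. It is a countable union of $\overline{\mathbb Q}$-subvarieties, so the enlarged collection is small. This proves the claim.

By Theorem 2.4, the measures (6.2) are proportional. Theorem E therefore applies to any two indices in $I$. So $f_0,\dots,f_k$ have the same type, and by independence they are exceptional. They are not all multiplicative, so they are all Lattès. Now Theorem 2.5 shows that the enlarged collection is dependent, a contradiction. ∎

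*Proof of Theorem A.* The implication (3)⇒(2) is (6.1), and (3)⇒(4) is immediate.

Assume (4). Since $T_i\wedge T_i=0$, we have $T_B\ne0$ for some $B$ with $|B|=r$. By Lemma 3.4(b), $B$ is independent, and it is maximal. Now $(\ast)$ and Lemma 3.4(a) give (1).

Over $\overline{\mathbb Q}$, (1) implies (5), as noted above. If (3) fails, take a minimal independent $I$ with $T_I=0$. Proposition 6.1 shows that both (2) and (5) fail. This proves the theorem over $\overline{\mathbb Q}$.

It remains to show over $\mathbb C$ that each of (1) and (2) implies (3). Fix an independent $I$, and discard the other pairs. After shrinking, spread the data out to a smooth morphism $\pi:\mathcal S\to W$ of smooth irreducible affine $\overline{\mathbb Q}$-varieties. Thus $S=\mathcal S_{w_0}$ for a $\overline{\mathbb Q}$-generic point $w_0\in W(\mathbb C)$. We may assume that there is an étale map $b:W\to\mathbb A^l$. Adjoin the auxiliary pairs $(g,b_j\circ\pi)$. The enlarged collection over $\mathcal S$ is independent.

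If (1) holds on $S$, it holds for the enlarged collection. Indeed, the $\overline{\mathbb Q}$-Zariski closures of the simultaneously preperiodic points of $S$ have dense union in $\mathcal S$. All $a_i$ are preperiodic on each such closure. Each closure dominates $W$, so it contains a dense set on which the $b_j$ are preperiodic too.

If (2) holds on $S$, it also holds for the enlarged collection. Indeed, a subset $J\subset I$ together with all $l$ auxiliary pairs has variation $\operatorname{var}(J)+l$ on $\mathcal S$. Omitting one auxiliary pair lowers the variation by at most one.

In both cases, the theorem over $\overline{\mathbb Q}$ gives $T_I\wedge\pi^*b^*(\mu_g^{\otimes l})\ne0$. By slicing, $T_I|_{\mathcal S_w}\ne0$ for a set of $w$ of positive Lebesgue measure. This set contains a $\overline{\mathbb Q}$-generic point $w$, and an automorphism of $\mathbb C$ over $\overline{\mathbb Q}$ carries $w$ to $w_0$. By (5.1) and (5.2), the mass of $T_I$ on a fibre is a limit of normalized algebraic intersection numbers. These are invariant under field automorphisms. Hence $T_I\ne0$ on $S$. ∎

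## 7. Applications

*Proof of Corollary B.* If postcritically finite parameters are dense, Theorem A gives $r\le\dim S$.

The converse is due to DeMarco [De], and we recall the argument. Shrink $S$ so that $S\to\mathcal M_d$ has finite fibres. Let $B$ be an independent set of $r\le\dim S$ critical points. By Theorem 2.1 and Lemma 3.3, on any positive-dimensional subvariety a marked point is either preperiodic, or preperiodic on a dense union of divisors. Applying this $r$ times gives a dense set on which all points of $B$ are preperiodic. Lemma 3.4(a) finishes the proof. ∎

For the remaining proofs, note that preperiodic points, preperiodic curves as in (R2), and algebraic subgroups as in (R3) are defined over any algebraically closed field of definition of the maps. For the curves, this holds because they contain infinitely many preperiodic points.

*Proof of Corollary C.* The "if" direction is proved in [DM2]. For the converse, apply Theorem A over the base $\mathcal X$, with the coordinate projections as marked points. It gives $\hat T_\Phi^{\,r}\wedge[\mathcal X]\ne0$, where $r$ is the rank. So it suffices to show that $r_{\Phi,\mathcal X}\le r$.

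Let $d$ be the common degree, and define $\Psi=(g_1,\dots,g_N)$ as follows. If $f_i$ is non-exceptional, put $g_i=f_i^2$. Otherwise let $g_i$ be induced by $[d]$ on the elliptic curve, or by $z\mapsto z^{d^2}$ on $\mathbb G_m$. All $g_i$ have degree $d^2$, so $\Psi$ is polarized. It commutes with an iterate of $\Phi$. The complement of the image of $\mathbb G_m$ in a multiplicative coordinate is totally invariant. We remove it whenever the marked point is not in it.

Take an independent set $B$ of size $r$. For $j\notin B$, the dependence of $B\cup\{j\}$ gives a hypersurface over $\overline{\mathbb C(S)}$ containing the marked point. On it, the coordinates in $B$ determine the $j$-th coordinate up to finitely many choices. Its Galois conjugates over $\mathbb C(S)$ come from relations of the same kind, and they all have finite $\Psi$-orbits. Let $H_j$ be the union of these orbits.

The set $\bigcap_{j\notin B}H_j$ is $\Psi$-invariant. It is cut out by $N-r$ hypersurfaces and has finite fibres over $(\mathbb P^1)^B$, so it has pure dimension $r$. Its components are therefore $\Psi$-preperiodic. Its closure contains the generic fibre of $\mathcal X$. Hence $r_{\Phi,\mathcal X}\le r$. ∎

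*Proof of Theorem D.* Put $n=\dim V-2$. Conjugacy classes have dimension 3, so $n\ge4$. Suppose that the pairs with at least $n$ common preperiodic points are dense in $V$. Consider the tuples $(f,g,x_1,\dots,x_n)$ in which the $x_j$ are distinct common preperiodic points. Their Zariski closure has an irreducible component $X$ dominating $V$, and these tuples are dense in $X$. Put $l=\dim X-\dim V$.

The variety $X$ is invariant under simultaneous conjugation. Apply Theorem A to the slice $(x_1,x_2,x_3)=(0,1,\infty)$. It shows that the $2n$ pairs $(f,x_j)$, $(g,x_j)$ have rank at most
$$\dim X-3=n+l-1 .$$
We obtain a contradiction by finding $n+l$ independent pairs.

Let $k=\overline{\mathbb C(V)}$, and let $(f_0,g_0)\in V(k)$ be the generic pair. Take indeterminates $u,v,\varpi,\xi_1,\dots,\xi_l$, and let $L$ be the algebraic closure of the field they generate over $k$. Give $L$ an extension of the $\varpi$-adic valuation. Put
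$$\gamma(z)=v+\frac{\varpi}{z-u}.$$
This is a generic Möbius transformation over $k$. So $(f_0,\gamma^{-1}g_0\gamma)$ is again a generic point of $V$ over $\mathbb C$, and it defines an embedding $\mathbb C(V)\to L$. Renumber so that $x_1,\dots,x_l$ is a transcendence basis of $\mathbb C(X)/\mathbb C(V)$. Extend the embedding to $\mathbb C(X)$, with
$$x_j=u+\sqrt\varpi\,\xi_j\qquad(j\le l).$$

Put $y_j=\gamma(x_j)$. The pair $(g,x_j)$ is conjugate to $(g_0,y_j)$. Write a bar for reduction. For every $j$ we have $\bar x_j=u$ or $\bar y_j=v$, and both hold for $j\le l$. So the collection
$$\{(f_0,x_j):\bar x_j=u\}\ \cup\ \{(g_0,y_j):\bar y_j=v\}$$
has at least $n+l$ members.

This collection is independent. The maps are non-exceptional, so only (R1) and (R2) can occur. Any such relation is defined over $k$, on which the valuation is trivial, so it also holds for the reductions. Since $u$ and $v$ are algebraically independent over $k$, this excludes (R1) and any relation between an $x_i$ and a $y_j$. Finally, the only irreducible $k$-curve through $(u,u)$ or $(v,v)$ is the diagonal. A relation between $x_i$ and $x_j$, or between $y_i$ and $y_j$, would thus force $x_i=x_j$, which is false for $i\ne j$. ∎
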